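\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\paragraph#1{\medskip\noindent\textbf{#1}}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\LL{\mathbb{L}}
\def\CC{\mathcal{C}}
\def\ZZ{\mathcal{Z}}
\def\DD{\mathcal{D}}
\def\eee{\mathrm{e}}
\def\dd{\mathrm{d}}
\def\l{\lambda}
\def\e{\epsilon}
\def\Be{\mathrm{B}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Directed polymers with complex weights]
{The fluctuation exponents of directed polymers with complex weights:
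An exactly solvable case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the free energy and the fluctuation exponents of a two-parameter
family of directed polymers on $\Z^2$ whose weights are complex, or real and of
both signs. For paths of length $n$, the logarithm of the modulus of the
partition function has variance of order $n^{2/3}$, and the paths that carry the
sum are displaced by an amount of order $n^{2/3}$. These are the
Kardar--Parisi--Zhang exponents, which have long been predicted for interfering
directed paths. To our knowledge, they had not been proved for any polymer with
cancellations. The proof combines a stationary version of the model with the
principle that a sum of complex exponentials in a glassy phase is as large as
its largest term.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Directed paths on the square lattice}
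Let $e_1,e_2$ be the standard basis of $\Z^2$, and put $e=e_1-e_2$. The
\textit{level} of $x$ is $\ell(x)=x_1+x_2$, and
$\LL_r=\{x\in\Z^2\colon \ell(x)=r\}$. The points of $\LL_0$ are $z_k=ke$,
$k\in\Z$. We write $x\le y$ for the coordinatewise order, and $x<y$ if in
addition $x\neq y$. For points on the same level, $x\preceq x'$ means
$x_1\le x_1'$, and we say that $x$ is to the left of $x'$.

Let $\K$ be $\R$ or $\C$. Given $(w_x)_{x\in\Z^2}$ in $\K$, we put the weight
$w_x$ on the edge $(x-e_1,x)$ and the weight $1-w_x$ on the edge $(x-e_2,x)$. The
\textit{partition function} $Z(x,y)$ is the sum, over all up-right paths from $x$
to $y$, of the product of the edge weights. Thus $Z(x,x)=1$, $Z(x,y)=0$ unless
$x\le y$, and
\begin{equation}\label{eq:rec}
Z(x,y)=w_yZ(x,y-e_1)+(1-w_y)Z(x,y-e_2),\qquad \ell(y)>\ell(x).
\end{equation}

\subsection{A model with signed or complex weights}
Let $\kappa\in\{1,2\}$ be the real dimension of $\K$, and put $\|z\|=|z|^\kappa$.
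Multiplication by $z$ scales Lebesgue measure on $\K$ by $\|z\|$. The norm of a
sum of $m$ terms is at most $m^2$ times the largest norm of a term. For
$\alpha,\beta>0$ with $\alpha+\beta<1$, the Riesz composition formula
\cite[Chapter~V]{Stein} reads
\begin{equation}\label{eq:riesz}
\int_\K\|z\|^{\alpha-1}\|1-z\|^{\beta-1}\dd z
=\pi^{\kappa/2}\gamma(\alpha)\gamma(\beta)\gamma(1-\alpha-\beta),
\qquad
\gamma(s)=\frac{\Gamma(\kappa s/2)}{\Gamma(\kappa(1-s)/2)}.
\end{equation}
We denote by $\Be(\alpha,\beta)$ the probability law on $\K$ whose density is
proportional to this integrand.

Throughout, $a,b>0$ are fixed with $\Lambda:=1-a-b>0$, and the $w_x$ are
independent with law $\Be(a,b)$. This law charges every open subset of $\K$.
Hence two paths that differ on a single square have a random relative sign or
phase, which no change of gauge removes. The logarithms of the moduli of the
weights have exponential tails. The weights themselves have infinite variance.

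\paragraph{Motivation and related literature.}
Sums over directed paths with signed weights were introduced by Nguyen, Spivak and
Shklovskii \cite{NSS} to describe interference in hopping conduction. The basic
question in dimension $1+1$ is whether the cancellations change the scaling
exponents. For positive weights one expects the Kardar--Parisi--Zhang (KPZ)
values, $1/3$ for the free energy and $2/3$ for the paths. For random signs and
phases, Zhang \cite{Zhang} proposed the values $1/2$ and $3/4$, while the replica
arguments and simulations in \cite{MKSW,MK} led to the KPZ values. The latter are
now the accepted prediction. They are also observed numerically for
two-dimensional Anderson localization \cite{SOP}.

The rigorous theory of complex partition functions is most complete for
mean-field models: polymers on trees \cite{DES}, the random energy model
\cite{KK}, branching Brownian motion \cite{HK}, and the weakly correlated
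continuous random energy model of Fels, Hartung and Klimovsky \cite{FHK}. We know
of no polymer on $\Z^2$ with cancellations for which either exponent has been
identified. Even for positive lattice polymers, the exponents are known
essentially only in solvable cases, starting with Sepp\"al\"ainen's log-gamma
polymer \cite{Sep}. The positive models closest to ours are the beta polymer
\cite{BC} and the inverse-beta polymer \cite{TLD}; see \cite{BRS,CN1,CN2} for
their stationary versions and exponents. The probabilistic proofs for these models
use that a sum is at least as large as each of its parts, and that ratios of
partition functions are monotone. Both facts fail in our setting.

One step of our proof resembles the description of the glassy phase in
\cite[Section~4]{FHK}. There, the terms that lie far below the maximum are
negligible, so that extreme value theory for the real part determines the complex
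sum. We establish a statement of this kind for all pairs of endpoints
simultaneously. It turns the polymer into a last passage problem, up to
logarithmic errors (Section~\ref{sec:lpp}). The proof in \cite{FHK} uses second
moments under an upper envelope. We also need an envelope, but we control
cancellations through the affine dependence on single weights.

Several other ingredients come from the theory of positive models. The change of
variables in Lemma~\ref{lem:burke} is that of the beta polymer \cite{BRS,CN1}; we
observe that it preserves a product probability measure on all of $\K^3$.
Lemma~\ref{lem:mgf} is a version of an identity of Rains \cite{Rains}, whose use
for tail bounds we take from Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}; see
also \cite{LS}. Proposition~\ref{prop:local} follows the comparison method of
Cator and Pimentel \cite{CP}; see also \cite{BBS}.

\subsection{Main results}
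Let $\psi=\gamma'/\gamma$. For $0<\l<\Lambda$, put
\begin{equation}\label{eq:fg}
f(\l)=\psi(a+\l)-\psi(a+b+\l),\qquad g(\l)=\psi(a+\l)-\psi(\l),
\end{equation}
and define
\begin{equation}\label{eq:F}
L_\l(y)=y_1f(\l)+y_2\,g(\l),\qquad F(y)=\min_{0<\l<\Lambda}L_\l(y),
\end{equation}
the latter for $y\in(0,\infty)^2$. All results hold for both choices of $\K$.

\begin{theorem}[Free energy]\label{thm:free}
Let $y^{(n)}\in\LL_n$ satisfy $y^{(n)}/n\to\xi\in(0,1)^2$. Then
\begin{equation}
\lim_{n\uparrow\infty}\frac1n\log\|Z(0,y^{(n)})\|=F(\xi)
\qquad\text{a.s.\ and in }L^2.
\end{equation}
\end{theorem}

For instance, if $\K=\C$ and $a=b=1/3$, then $|Z(0,(n,n))|^{1/n}\to27$.

For $\delta\in(0,1/2)$, let
$\CC_\delta=\{y\in\Z^2\colon \min(y_1,y_2)\ge\delta\ell(y)>0\}$. The positive
constants $c,C,t_0$ below depend only on $\K,a,b,\delta$ and may change from line
to line.

\paragraph{Fluctuations of the free energy.}
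The first exponent is $1/3$.

\begin{theorem}\label{thm:chi}
Let $y\in\CC_\delta$ and $n=\ell(y)$. For $0\le s\le cn^{2/3}$,
\begin{equation}\label{eq:tail}
\P\left(\big|\log\|Z(0,y)\|-F(y)\big|\ge sn^{1/3}\right)\le C\eee^{-cs^{3/2}}.
\end{equation}
Moreover, for all $n$ large enough,
\begin{equation}\label{eq:var}
cn^{2/3}\le\Var\big(\log\|Z(0,y)\|\big)
\le\E\big(\log\|Z(0,y)\|-F(y)\big)^2\le Cn^{2/3}.
\end{equation}
\end{theorem}

\paragraph{Fluctuations of the paths.}
There is no Gibbs measure, so we locate the paths through their contributions to
the sum. Let $x^0$ be a point of $\LL_{\lfloor n/2\rfloor}$ closest to $y/2$. Then
\begin{equation}\label{eq:Tk}
Z(0,y)=\sum_kT_k,\qquad T_k=Z(0,x^0+ke)\,Z(x^0+ke,y),
\end{equation}
where $T_k$ collects the paths whose midpoint is displaced by $k$. The second
exponent is $2/3$.

\begin{theorem}\label{thm:xi}
For every $\e>0$ there is $\theta\in(0,1)$ such that the following holds. For all
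$y\in\CC_\delta$ with $n=\ell(y)$ large enough, with probability at least $1-\e$,
\begin{equation}\label{eq:xi}
\sum_{|k|\le\theta n^{2/3}}|T_k|+\sum_{|k|\ge\theta^{-1}n^{2/3}}|T_k|
\le\eee^{-\theta n^{1/3}}|Z(0,y)|.
\end{equation}
\end{theorem}

\begin{remark}
(1) Cancellations in this model can be exponentially strong. Constants solve
\eqref{eq:rec}, so $\sum_{x\in\LL_0}Z(x,y)=1$ whenever $\ell(y)\geq0$. Yet some
terms of this sum are exponentially large, by Theorem~\ref{thm:free} and
Lemma~\ref{lem:shape}. The largest-term principle is therefore false for some
natural sums, and has to be proved for those we use.
\\
(2) As for positive polymers, the proof depends on the particular law of the
weights. The model of \cite{NSS} with weights $\pm1$ remains open. We also do not
identify the limit law in Theorem~\ref{thm:chi}.
\end{remark}

\paragraph{Outline of the article.}
Section~\ref{sec:stat} constructs the stationary model. Section~\ref{sec:upper}
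bounds the probability of cancellations and gives an upper envelope, and
Section~\ref{sec:lower} treats the lower tail. In Section~\ref{sec:lpp} we compare
the polymer with last passage percolation, and its increments with random walks.
Theorems~\ref{thm:chi} and~\ref{thm:xi} are proved in Section~\ref{sec:fluct}, and
Theorem~\ref{thm:free} in Section~\ref{sec:free}.

\section{The stationary model}\label{sec:stat}

We begin with the properties of $F$.

\begin{lemma}\label{lem:shape}
We have $f'>0>g'$. The minimum in \eqref{eq:F} is attained at a unique point
$\l(y)$, which is a smooth function of $y_1/y_2$ with strictly negative
derivative. In particular, $F$ is smooth and homogeneous of degree one. There is a
direction $\xi^*\in(0,1)^2$ with $F(\xi^*)>0$.
\end{lemma}

\begin{proof}
We have $\psi(s)=\psi(1-s)$, and the series for the digamma function gives
\begin{equation}
\varrho(s):=-\psi''(s)=2\sum_{j\ge0}\left((s+2j/\kappa)^{-3}
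+(1-s+2j/\kappa)^{-3}\right),\qquad 0<s<1.
\end{equation}
Hence
\begin{equation}
f'(\l)=\int_{a+\l}^{a+b+\l}\varrho>0,\qquad -g'(\l)=\int_\l^{a+\l}\varrho>0 .
\end{equation}
As a sum of strictly log-convex functions, $\varrho$ is strictly log-convex. The
logarithmic derivatives of $f'$ and $-g'$ are weighted averages of the increasing
function $\varrho'/\varrho$ over the two intervals of integration. Therefore
$-g'/f'$ has strictly negative derivative. It tends to $\infty$ as
$\l\downarrow0$ and to $0$ as $\l\uparrow\Lambda$. So $\l(y)$ is the unique
solution of $-g'/f'=y_1/y_2$, and it has the stated properties.

At $\l=\Lambda/2$ we have $f=g=\psi(a+\Lambda/2)-\psi(\Lambda/2)$. This is
positive, because $\psi$ is strictly concave and symmetric about $1/2$, and
$\Lambda/2<a+\Lambda/2<1-\Lambda/2$. Choose $\xi^*$ with $\l(\xi^*)=\Lambda/2$.
\end{proof}

A \textit{$\l$-pair} is a pair of independent variables $U\sim\Be(a+\l,b)$ and
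$V\sim\Be(1-a-\l,a)$. Both laws exist for $0<\l<\Lambda$. By \eqref{eq:riesz} and
the symmetry of $\psi$, for $0<\mu<\Lambda$,
\begin{equation}\label{eq:mellin}
\E\|U\|^{\mu-\l}=\exp\int_\l^\mu f,\qquad \E\|V\|^{\l-\mu}=\exp\int_\mu^\l g .
\end{equation}
In particular, $\E\log\|U/V\|=f(\l)-g(\l)=L_\l(e)$.

Fix $\l_1,\l_2\in(0,\Lambda)$. Let $(U_k,V_k)_{k\in\Z}$ be independent of each
other and of $w$, and let them be $\l_1$-pairs for $k\ge1$ and $\l_2$-pairs for
$k\le0$. Define $\ZZ$ on $\LL_{-1}\cup\LL_0$ by
\begin{equation}
\ZZ(0)=1,\qquad \ZZ(z_k)=U_k\,\ZZ(z_k-e_1),\qquad \ZZ(z_{k-1})=V_k\,\ZZ(z_k-e_1).
\end{equation}
On the positive levels, define $\ZZ$ by the recursion \eqref{eq:rec}. Then
\begin{equation}\label{eq:bdry}
\ZZ(y)=\sum_k\ZZ(z_k)Z(z_k,y),\qquad \ell(y)\ge1 .
\end{equation}
We call this the $(\l_1,\l_2)$-model. The process $S_k=\log\|\ZZ(z_k)\|$ is a
two-sided random walk with steps $\log\|U_k/V_k\|$. The \textit{increment} of an
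edge $(x-e_i,x)$ is $\ZZ(x)/\ZZ(x-e_i)$.

\begin{lemma}\label{lem:burke}
In the $(\l,\l)$-model, the increments along any finite down-right path in
$\{\ell\ge-1\}$ are independent. The horizontal ones have the law of $U$ and the
vertical ones that of $V$, where $(U,V)$ is a $\l$-pair.
\end{lemma}

\begin{proof}
Let $U$ and $V$ be the increments on the bottom and left sides of a unit square,
and let $w$ be the weight at its upper right corner. With $T=wV+(1-w)U$, the
increments on the top and right sides are $U'=T/V$ and $V'=T/U$. Put
$w'=U(V-1)/(V-U)$. We claim that $(U,V,w)\mapsto(U',V',w')$ preserves the law of a
$\l$-pair and an independent weight.

Substitution shows that the map leaves invariant
\begin{equation}
\rho=U/V,\qquad p=(1-U)(1-w),\qquad q=(V-1)w,
\end{equation}
and hence also $T=1+q-p$. The joint density of $(U,V,w)$ is a constant times
\begin{equation}
\|\rho\|^{a+\l}\,\|p\|^{b-1}\,\|q\|^{a-1}\,\|U\|^{-1}.
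\end{equation}
Off a null set, $(\rho,T,U)$ are coordinates on $\K^3$, and
$\dd U\dd V\dd w=\|\rho(1-\rho)\|^{-1}\dd\rho\,\dd T\,\dd U$. In these coordinates
the map is $U\mapsto\rho T/U$, which preserves $\dd U/\|U\|$. This proves the
claim.

The assertion of the lemma holds by construction for the staircase through
$\LL_{-1}\cup\LL_0$. Any path in the statement is part of a path obtained from this
staircase by flipping finitely many corners upwards. Each flip uses a new weight,
so by the claim it preserves the assertion.
\end{proof}

Put $\DD(y)=\ZZ(y-e_1)-\ZZ(y-e_2)$.

\begin{lemma}\label{lem:mgf}
Let $y_1,y_2\ge1$ and $t=\l_2-\l_1$, which may have either sign. In the
$(\l_1,\l_2)$-model,
\begin{align}
\E\|\ZZ(y)\|^t&=\exp\int_{\l_1}^{\l_2}L_\mu(y)\,\dd\mu,\label{eq:mgf1}\\
\E\|\DD(y)\|^t&=\E\|V/U-1\|^t\,\exp\int_{\l_1}^{\l_2}L_\mu(y-e_2)\,\dd\mu,
\label{eq:mgf2}
\end{align}
where $(U,V)$ is a $\l_2$-pair.
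\end{lemma}

\begin{proof}
Let $m=y_1$ and $r=\ell(y)$, and work first in the $(\l_2,\l_2)$-model. The point
$z_m$ lies in the column of $y$, so $\ZZ(y)/\ZZ(z_m)$ is a product of $r$ vertical
increments. By Lemma~\ref{lem:burke} and \eqref{eq:mellin},
\begin{equation}
\E\big[\|\ZZ(y)\|^t\,\|\ZZ(z_m)\|^{-t}\big]=\exp\Big(r\int_{\l_1}^{\l_2}g\Big).
\end{equation}
The factor $\|\ZZ(z_m)\|^{-t}=\prod_{k=1}^m\|U_k\|^{-t}\|V_k\|^t$ equals
$\exp(m\int_{\l_1}^{\l_2}(g-f))$ times the density that turns the pairs
$1,\dots,m$ into $\l_1$-pairs. The pairs with $k>m$ do not enter $\ZZ(y)$. This
gives \eqref{eq:mgf1}.

For \eqref{eq:mgf2}, use the down-right path that visits $y-e_1$, $y-e_1-e_2$ and
$y-e_2$, and then descends to $z_m$. If $V$ and $U$ are its first two increments,
then $\DD(y)=(V/U-1)\ZZ(y-e_2)$. Now argue as before.
\end{proof}

From now on, the parameters $\l_1,\l_2$ stay in a compact subset of $(0,\Lambda)$
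determined by $\delta$. The steps of $S$ then have uniformly bounded exponential
moments. The maximal inequality for exponential martingales gives, for
$0<t\le t_0$ and $r\ge1$,
\begin{equation}\label{eq:rw}
\P\left(\exists k\in\Z\colon |S_k-\E S_k|\ge t|k|+t^2r\right)\le4\eee^{-ct^3r}.
\end{equation}

\section{Upper envelope}\label{sec:upper}

The main result of this section is Proposition~\ref{prop:env}. We first show that
the relevant sums are rarely much smaller than their terms. For
$\ell(x)<\ell(y)$, put
\begin{equation}
D(x,y)=Z(x,y-e_1)-Z(x,y-e_2),\qquad G(x,y)=\log\|D(x,y)\| .
\end{equation}
These depend only on the weights at levels strictly between $\ell(x)$ and
$\ell(y)$. We have $D(x,x+e_i)=\pm1$, and $G(x,y)=-\infty$ unless $x<y$. From
\eqref{eq:rec},
\begin{equation}\label{eq:step}
Z(x,y)=Z(x,y-e_2)+w_yD(x,y)=Z(x,y-e_1)-(1-w_y)D(x,y).
\end{equation}
Cutting the paths at a level $r$ with $\ell(x)<r<\ell(y)$ gives
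\begin{equation}\label{eq:cut}
D(x,y)=\sum_{z\in\LL_r}Z(x,z)D(z,y).
\end{equation}
By \eqref{eq:step} and \eqref{eq:cut}, for $x<z<y$,
\begin{equation}\label{eq:slope}
D(x,y)\text{ is an affine function of $w_z$ with slope }D(x,z)D(z,y).
\end{equation}
This is the reason for working with $D$ rather than $Z$.

\begin{remark}[Reflection]\label{rem:refl}
Let $\check Z,\check D,\check G$ be built from the weights $\check w_z=w_{-z}$,
which have the same law as $w$. Then $G(x,y)=\check G(-y,-x)$. Indeed, for
$\ell(y)\ge\ell(x)+2$, \eqref{eq:step} gives
\[
D(x,y)=w_{y-e_1}D(x,y-e_1)+(1-w_{y-e_2})D(x,y-e_2).
\]
By the path expansion, $y\mapsto\check Z(-y,-x')$ satisfies the same recursion for
$\ell(y)>\ell(x')$. So $D(x,y)=\check Z(-y,-x-e_1)-\check Z(-y,-x-e_2)
=\check D(-y,-x)$, since the two sides agree at level $\ell(x)+1$.
\end{remark}

Let $W$ be any of $w_x,U_k,V_k$. Its density is bounded in $L^{1+c}$ and decays
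polynomially. Hence, uniformly in $p,q\in\K$ and $s\ge0$,
\begin{equation}\label{eq:small}
\P\big(\|p+qW\|<\eee^{-s}\|q\|\big)
+\P\big(\max(\|W\|,\|1-W\|)>\eee^s\big)\le C\eee^{-cs}.
\end{equation}

\begin{lemma}\label{lem:cancel}
Let $s\ge0$. For $x<y$, and in \eqref{eq:c2} for $x<z<y$,
\begin{align}
\P\big(\log\|Z(x,y)\|<G(x,y)-s\big)&\le C\eee^{-cs},\label{eq:c1}\\
\P\big(G(x,y)<G(x,z)+G(z,y)-s\,\big|\,(w_u)_{u\ne z}\big)&\le C\eee^{-cs},
\label{eq:c2}\\
\P\big(G(x,y)<-C\ell(y-x)-s\big)&\le C\eee^{-cs}.\label{eq:c3}
\end{align}
In the $(\l_1,\l_2)$-model, for $y>0$ and $r=\ell(y)$,
\begin{equation}\label{eq:c4}
\P\Big(\big|\log\|\ZZ(y)\|-\max_k\big(S_k+\log\|Z(z_k,y)\|\big)\big|>s\Big)
\le Cr\eee^{-cs}.
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{eq:step}, \eqref{eq:slope} and
\eqref{eq:small}.

For \eqref{eq:c3}, fix an up-right path $x=x^0,\dots,x^m=y$. By \eqref{eq:c2}, for
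$1\le j<m$ the variable $(G(x,x^j)-G(x,x^{j+1}))_+$ has an exponential tail
conditionally on the levels below $\ell(x^j)$. It is determined by the levels up
to $\ell(x^j)$. So the sum of these variables has an exponential moment bounded by
$C^m$. Since $G(x,x^1)=0$, \eqref{eq:c3} follows.

For \eqref{eq:c4}, we may assume $s\ge2\log(r+1)$. The sum \eqref{eq:bdry} has
$r+1$ terms, so only the lower bound on $\|\ZZ(y)\|$ needs proof. Let $k\ge1$. The
terms with index at least $k$ are proportional to $U_k$, and the others do not
involve $U_k$. By \eqref{eq:small}, the sum of the former has norm at most
$\eee^s\|\ZZ(y)\|$, except with probability $C\eee^{-cs}$. For $k\le-1$, the same
holds for the sum of the terms with index at most $k$, by using $V_{k+1}$. Each
single term is a signed sum of at most three quantities among these partial sums
and $\ZZ(y)$. A union bound concludes the proof.
\end{proof}

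In the next three propositions, the bounds are trivial for $t^3r\le1$. In their
proofs we therefore assume $t^3r\ge1$. Then $t^2r\ge r^{1/3}$, so that
$\log(r+1)\le Ct^2r$ and $r\eee^{-ct^2r}\le C\eee^{-c't^3r}$ for some $c'>0$.

\begin{proposition}[Upper envelope]\label{prop:env}
Let $y\in\CC_\delta$, $r=\ell(y)$, $\l=\l(y)$ and $0<t\le t_0$. With probability
at least $1-C\eee^{-ct^3r}$, for all $k\in\Z$,
\begin{equation}
\max\big(\log\|Z(z_k,y)\|,\,G(z_k,y)\big)\le L_\l(y-z_k)-t|k|+Ct^2r .
\end{equation}
\end{proposition}

\begin{proof}
As $f'-g'>0$, there is a constant $A$ with $L_{\l+At}(e)\ge L_\l(e)+2t$ and
$L_{\l-At}(e)\le L_\l(e)-2t$. Take $\l_1=\l+At$ and $\l_2=\l_1+t$. Since $\l$
minimizes $\mu\mapsto L_\mu(y)$, we have $L_\mu(y)\le F(y)+Ct^2r$ on
$[\l_1,\l_2]$. By \eqref{eq:mgf1} and Markov's inequality,
\begin{equation}
\log\|\ZZ(y)\|\le F(y)+(C+1)t^2r,
\end{equation}
except with probability $\eee^{-t^3r}$. By \eqref{eq:rw},
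$S_k\ge L_\l(z_k)+tk-t^2r$ for all $k\ge0$, except with probability
$4\eee^{-ct^3r}$. Now \eqref{eq:c4} with $s=t^2r$ gives the bound on
$\log\|Z(z_k,y)\|$ for $k\ge0$. For $k\le0$, take $\l_2=\l-At$ and $\l_1=\l_2-t$.
The bound on $G$ follows from \eqref{eq:c1} with $s=t^2r$ and a union bound.
\end{proof}

\section{The lower tail}\label{sec:lower}

\begin{proposition}\label{prop:lower}
Let $y\in\CC_\delta$, $r=\ell(y)$ and $0<t\le t_0$. Then
\begin{equation}
\P\big(G(0,y)<F(y)-Ct^2r\big)\le C\eee^{-ct^3r}.
\end{equation}
\end{proposition}

We first prove a version in which the starting point may be moved.

\begin{proposition}\label{prop:free}
Let $y\in\CC_\delta$, $r=\ell(y)$ and $0<t\le t_0$. With probability at least
$1-C\eee^{-ct^3r}$, there is $k$ such that
\begin{equation}
|k|\le Ctr\qquad\text{and}\qquad G(z_k,y)\ge F(y-z_k)-Ct^2r .
\end{equation}
\end{proposition}

\begin{proof}
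Let $\l=\l(y)$, $\l_1=\l+t$ and $\l_2=\l-t$. By \eqref{eq:small} and the
Cauchy--Schwarz inequality, $\E\|V/U-1\|^{-2t}\le C$ if $t_0$ is small. Also,
$L_\mu(y-e_2)\ge F(y)-C$. So \eqref{eq:mgf2} gives
$\E\|\DD(y)\|^{-2t}\le C\eee^{-2tF(y)}$. Together with \eqref{eq:rw}, this shows
that, with probability at least $1-C\eee^{-ct^3r}$,
\begin{equation}
\log\|\DD(y)\|\ge F(y)-t^2r,\qquad
S_k\le L_\l(z_k)+At|k|+t^2r\quad\text{for all }k,
\end{equation}
where $A$ is a constant. The sum $\DD(y)=\sum_k\ZZ(z_k)D(z_k,y)$ has at most $r+1$
nonzero terms. Hence some $k$ satisfies
\begin{equation}
G(z_k,y)\ge L_\l(y-z_k)-At|k|-Ct^2r .
\end{equation}
Proposition~\ref{prop:env}, applied with $2At$ in place of $t$, forces
$|k|\le Ctr$. Finally, $L_\l\ge F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We move from $y$ towards the origin, halving the level at each step. Put
\begin{equation}
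r_j=\lfloor2^{-j}r\rfloor,\qquad \tau_j=2^{2j/5}t,\qquad
J=\min\{j\colon \tau_j>\tau\},
\end{equation}
where $\tau\ge t_0$ is a small constant. Since $t^3r\ge1$, we have
$r_j\ge c\tau^{-3}$ for $j\le J$. Moreover,
\begin{equation}\label{eq:sums}
\sum_{j\le J}\tau_j\le C\tau,\qquad
\sum_{j\le J}\tau_j^2r_j\le Ct^2r,\qquad
\sum_{j\le J}\eee^{-c\tau_j^3r_j}\le C\eee^{-c't^3r}.
\end{equation}

Let $y^0=y$. Suppose that $j<J$ and that $y^j\in\LL_{r_j}\cap\CC_{\delta/2}$ has
been chosen using only the levels above $r_j$. Apply Proposition~\ref{prop:free}
with parameter $\tau_j$ and endpoint $y^j$, taking as origin a point of
$\LL_{r_{j+1}}$ closest to the segment $[0,y^j]$. Except with conditional
probability $C\eee^{-c\tau_j^3r_j}$, we obtain $y^{j+1}\in\LL_{r_{j+1}}$ within
distance $C\tau_jr_j$ of the segment, such that
\begin{equation}
G(y^{j+1},y^j)\ge F(y^j-y^{j+1})-C\tau_j^2r_j
\ge F(y^j)-F(y^{j+1})-C\tau_j^2r_j .
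\end{equation}
The second inequality is Taylor's formula: $\nabla F$ is constant on the segment,
and the second derivatives of $F$ are $O(1/r_j)$ at the points involved. The
directions of $y^{j+1}$ and $y^j$ differ by $O(\tau_j)$. By \eqref{eq:sums}, all
$y^j$ stay in $\CC_{\delta/2}$ if $\tau$ is small.

The choice of $y^{j+1}$ uses only the levels above $r_{j+1}$. So \eqref{eq:c2}
applies with $z=y^{j+1}$ and $s=\tau_j^2r_j$. Except with conditional probability
$C\eee^{-c\tau_j^3r_j}$, we arrive at
\begin{equation}\label{eq:chain}
G(0,y^j)-F(y^j)\ge G(0,y^{j+1})-F(y^{j+1})-C\tau_j^2r_j .
\end{equation}
At the last step, $\tau<\tau_J\le2\tau$. Thus \eqref{eq:c3} with $s=r_J$ gives
$G(0,y^J)-F(y^J)\ge-C\tau_J^2r_J$, except with probability
$C\eee^{-c\tau_J^3r_J}$. Now sum \eqref{eq:chain} over $j$ and use
\eqref{eq:sums}.
\end{proof}

\section{Comparison with last passage percolation}\label{sec:lpp}

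\subsection{The largest term}
We now show that $G$ behaves like a last passage time, simultaneously for all
endpoints. Put $\eta=\log^2n$.

\begin{proposition}\label{prop:lpp}
There are events $\Omega_n$ with $\P(\Omega_n)\to1$ on which the following holds
for all $x<y$ in $[-3n,3n]^2$.
\begin{itemize}
\item[(i)] $\big|\log\|Z(x,y)\|-G(x,y)\big|\le4\eta$.
\item[(ii)] For $\ell(x)<r<\ell(y)$,
\[
-5\eta\le\max_{z\in\LL_r}\big(G(x,z)+G(z,y)\big)-G(x,y)\le\eta .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Fix an up-right path $0=\pi^0,\pi^1,\dots$ that stays at bounded distance from the
ray $\R_+\xi^*$, with $\xi^*$ from Lemma~\ref{lem:shape}. Let $\Omega_n$ be the
event that, for all points of the box and all $1\le j\le12n$,
\begin{gather}
\log\|Z(x,y)\|\ge G(x,y)-\eta,\qquad
G(x,y)\ge G(x,z)+G(z,y)-\eta\quad(x<z<y),\label{eq:good1}\\
\max(\|w_y\|,\|1-w_y\|)\le\eee^\eta,\qquad G(y-\pi^j,y)\ge-\eta .\label{eq:good2}
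\end{gather}
Each of these polynomially many conditions fails with probability at most
$C\eee^{-c\eta}$. For the first three, this is \eqref{eq:c1}, \eqref{eq:c2} and
\eqref{eq:small}. For the last one, let $c_1$ be a small constant. Use
\eqref{eq:c3} if $j\le c_1\eta$. Otherwise, use $F(\xi^*)>0$ and
Proposition~\ref{prop:lower} with a small constant $t$. Hence $\P(\Omega_n)\to1$.

For (i), it remains to bound $Z$ from above. Let $m=\ell(y-x)$ and $y^j=y-\pi^j$.
By \eqref{eq:step}, for $j<m$ the difference $Z(x,y^j)-Z(x,y^{j+1})$ equals
$w_{y^j}D(x,y^j)$ or $-(1-w_{y^j})D(x,y^j)$. It vanishes unless $x<y^j$. If
$x<y^j<y$, then \eqref{eq:good1} and \eqref{eq:good2} give
\begin{equation}
G(x,y^j)\le G(x,y)-G(y^j,y)+\eta\le G(x,y)+2\eta .
\end{equation}
So each difference has norm at most $\eee^{G(x,y)+3\eta}$. The same bound holds
for $Z(x,y^m)$: it is zero unless $y^m=x$, in which case it equals $1$ and
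$G(x,y)\ge-\eta$. Summing these $m+1$ quantities proves (i) for large $n$.

The upper bound in (ii) is part of \eqref{eq:good1}. The lower bound follows from
\eqref{eq:cut} and (i).
\end{proof}

For positive weights, planarity yields a monotonicity of ratios. The next lemma is
our substitute for it.

\begin{lemma}[Crossing]\label{lem:cross}
Let $x\preceq x'$ lie on one level and $y\preceq y'$ on a higher level, all in
$[-3n,3n]^2$. On $\Omega_n$,
\begin{equation}\label{eq:cross}
G(x,y')+G(x',y)\le G(x,y)+G(x',y')+C\log^3n .
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{eq:cross} with error $12j\eta$ when the levels differ by at most
$2^j$. We may assume that $x\ne x'$, $y\ne y'$, and that the left side is finite.
This is impossible for adjacent levels, which settles $j=0$.

For $j\ge1$, take a level halfway between the two. Let $z$ and $z'$ on this level
attain the maximum in Proposition~\ref{prop:lpp}(ii) for $(x,y')$ and $(x',y)$,
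respectively. The left side of \eqref{eq:cross} is at most
\begin{equation}
G(x,z)+G(z,y')+G(x',z')+G(z',y)+10\eta .
\end{equation}
If $z\preceq z'$, apply the induction hypothesis to $G(z,y')+G(z',y)$, and then
concatenate along $x,z,y$ and $x',z',y'$. If $z'\preceq z$, apply it to
$G(x,z)+G(x',z')$, and concatenate along $x,z',y$ and $x',z,y'$. Each of the two
concatenations costs at most $\eta$.
\end{proof}

\subsection{Increments and random walks}

\begin{proposition}\label{prop:local}
For all $K,\e>0$ there is $M$ such that the following holds for all
$y\in\CC_\delta$ with $r=\ell(y)$ large enough. There are two-sided random walks
$B^+$ and $B^-$, with $B^\pm_0=0$, such that:
\begin{itemize}
\item[(a)] They are functions of the weights on the levels $1,\dots,r-1$ and of
independent auxiliary variables.
\item[(b)] Their steps have mean at most $CMr^{-1/3}$ in absolute value, variance
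in $[c,C]$, and third absolute moment at most $C$.
\item[(c)] With probability at least $1-\e$, for all $|j|,|k|,|l|\le Kr^{2/3}$
with $k\le l$, the quantity
\[
G(z_j,y+le)-G(z_j,y+ke)-(l-k)L_{\l(y)}(e)
\]
lies between $B^-_l-B^-_k-\log^4r$ and $B^+_l-B^+_k+\log^4r$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\l^\pm=\l(y)\pm Mr^{-1/3}$, and let $h^\pm=\log\|\ZZ\|$ in the
$(\l^\pm,\l^\pm)$-model. In defining $h^\pm$, we replace the weights on $\LL_r$ by
independent copies. This does not affect the values of $G$ in (c). Put
\begin{equation}
B^\pm_k=h^\pm(y+ke)-h^\pm(y)-kL_{\l(y)}(e).
\end{equation}
Then (a) holds, and (b) follows from Lemma~\ref{lem:burke}. We prove the upper
bound in (c). The lower bound is obtained in the same way, by exchanging left and
right and using $\l^-$.

Let $I_0=\{z_j\colon |j|\le Kr^{2/3}\}$ and
$I_r=\{y+ke\colon |k|\le Kr^{2/3}\}$. Write $\Phi(z,u)=h^+(z)+G(z,u)$ for
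$z\in\LL_0$ and $u\in I_r$. By \eqref{eq:c4} and Proposition~\ref{prop:lpp}, with
probability tending to one, $\Omega_r$ occurs and
\begin{equation}\label{eq:hmax}
\big|h^+(u)-\max_z\Phi(z,u)\big|\le5\log^2r\qquad\text{for all }u\in I_r .
\end{equation}

\textit{Step 1: the maximizer for the leftmost point $u^*$ of $I_r$.}
By Lemma~\ref{lem:shape}, there is $m\ge(cM-K)r^{2/3}-C$ with
$\l(u^*-z_m)=\l^++O(1/r)$. Take $z_m$ as the origin and let $t=sr^{-1/3}$. We
apply Proposition~\ref{prop:lower} and \eqref{eq:rw} with parameter $t$, and
Proposition~\ref{prop:env} with parameter $2t$. With probability at least
$1-C\eee^{-cs^3}$, they give
\begin{equation}
\Phi(z_{m+k},u^*)-\Phi(z_m,u^*)\le-t|k|+Ct^2r\qquad\text{for all }k .
\end{equation}
So the maximizer $z^*$ of $\Phi(\cdot,u^*)$ is within $Csr^{2/3}$ of $z_m$. We
choose first $s$ and then $M$ large. Then $z^*$ lies to the right of $I_0$ with
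probability at least $1-\e/3$.

\textit{Step 2: the other points.}
Let $u\in I_r$, and let $z$ maximize $\Phi(\cdot,u)$. If $z\preceq z^*$, then
Lemma~\ref{lem:cross} gives
\begin{equation}
\Phi(z^*,u)\ge\Phi(z,u)+\Phi(z^*,u^*)-\Phi(z,u^*)-C\log^3r
\ge\Phi(z,u)-C\log^3r .
\end{equation}
Thus in either case there is $z'$ to the right of $I_0$ with
$\Phi(z',u)\ge h^+(u)-C\log^3r$. For $x\in I_0$ and $u\preceq v\in I_r$,
Lemma~\ref{lem:cross} and \eqref{eq:hmax} now yield
\begin{equation}
G(x,v)-G(x,u)\le\Phi(z',v)-\Phi(z',u)+C\log^3r
\le h^+(v)-h^+(u)+\log^4r .
\end{equation}
This is the upper bound in (c).
\end{proof}

\section{Fluctuations}\label{sec:fluct}

Let $y\in\CC_\delta$, $n=\ell(y)$ and $\l=\l(y)$. With $x^0$ as in \eqref{eq:Tk},
put
\begin{equation}
H(k)=G(0,x^0+ke)+G(x^0+ke,y).
\end{equation}
On $\Omega_n$, whenever $T_k\neq 0$,
\begin{equation}\label{eq:TH}
\log\|T_k\|=H(k)+O(\eta),\qquad
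\log\|Z(0,y)\|=\max_lH(l)+O(\eta).
\end{equation}
We apply the earlier results to the two halves of the system, below and above the
level of $x^0$. Remark~\ref{rem:refl} exchanges the roles of starting point and
endpoint. The two halves use disjoint sets of weights. So, by
Proposition~\ref{prop:local}(a), the random walks attached to them can be taken
independent. Both $\l(x^0)$ and $\l(y-x^0)$ equal $\l+O(1/n)$. Replacing them by
$\l$ therefore changes the linear terms below by $O(1)$ only.

\subsection{Proof of Theorem~\ref{thm:xi}}
\textit{Large displacements.}
Let $t=sn^{-1/3}$ with $s\ge1$ fixed. Apply Proposition~\ref{prop:env} to the
upper half and to the reflected lower half. With probability at least
$1-C\eee^{-cs^3}$,
\begin{equation}
H(k)\le F(y)-2t|k|+Ct^2n\qquad\text{for all }k .
\end{equation}
By Proposition~\ref{prop:lower} and Proposition~\ref{prop:lpp}(ii),
$\max H\ge F(y)-Ct^2n$ with probability at least $1-C\eee^{-cs^3}-o(1)$. On both
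events,
\begin{equation}\label{eq:far}
H(k)\le\max H-n^{1/3}\qquad\text{for all }|k|\ge Csn^{2/3}.
\end{equation}
We choose $s$ so that \eqref{eq:far} fails with probability at most $\e/4$ for
large $n$.

\textit{Small displacements.}
Apply Proposition~\ref{prop:local} to the lower half and to the reflected upper
half. The linear terms cancel. With probability at least $1-\e/4$, for all
$k\le l$ in $[-n^{2/3},n^{2/3}]$,
\begin{equation}\label{eq:sand}
W^-_l-W^-_k-3\log^4n\le H(l)-H(k)\le W^+_l-W^+_k+3\log^4n .
\end{equation}
Here each of $W^\pm$ is a sum of two independent random walks as in
Proposition~\ref{prop:local}(b), and $W_0^\pm=0$.

By the invariance principle, every subsequential limit of
$u\mapsto n^{-1/3}W^\pm_{\lfloor un^{2/3}\rfloor}$ is a Brownian motion. Its drift
is bounded by $CM$, and its variance lies in $[c,C]$. Such a process is continuous
and has a positive maximum on $[0,1]$. Hence we can choose first $\theta'>0$ and
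then $\theta>0$ such that, for large $n$, with probability at least $1-\e/4$,
\begin{equation}
\max_{0\le l\le n^{2/3}}W^-_l\ge3\theta'n^{1/3},\qquad
\max_{|k|\le\theta n^{2/3}}\big(|W^+_k|+|W^-_k|\big)\le\theta'n^{1/3}.
\end{equation}
We use \eqref{eq:sand} to compare all values of $H$ with $H(0)$, and obtain
\begin{equation}\label{eq:near}
H(k)\le\max H-\theta'n^{1/3}\qquad\text{for all }|k|\le\theta n^{2/3}.
\end{equation}
There are at most $n+1$ nonzero terms $T_k$. So \eqref{eq:TH}, \eqref{eq:far} and
\eqref{eq:near} imply \eqref{eq:xi}, after decreasing $\theta$. \qed

\subsection{Proof of Theorem~\ref{thm:chi}}
\textit{Upper bounds.}
Combine Proposition~\ref{prop:env} for $k=0$, Proposition~\ref{prop:lower} and
\eqref{eq:c1}. For $0<t\le t_0$, they give
\begin{equation}
\P\left(\big|\log\|Z(0,y)\|-F(y)\big|>Ct^2n\right)\le C\eee^{-ct^3n},
\end{equation}
which is \eqref{eq:tail}. Next, we have the crude bound
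\begin{equation}
\log\|Z(0,y)\|\le2n\log2+\sum_{0<z\le y}\log_+\max(\|w_z\|,\|1-w_z\|).
\end{equation}
Together with \eqref{eq:c1} and \eqref{eq:c3}, it shows that
$\E(\log\|Z(0,y)\|)^4\le Cn^8$. Deviations larger than $cn$ have probability at
most $C\eee^{-c'n}$. By the Cauchy--Schwarz inequality, their contribution to the
second moment is negligible. Integrating \eqref{eq:tail} now gives the last
inequality in \eqref{eq:var}.

\textit{Lower bound.}
Let $j=\lfloor\theta n^{2/3}\rfloor$, with $\theta\in(0,1)$ to be chosen. The
variables
\begin{equation}
X=\log\|Z(0,y)\|,\qquad X'=\log\|Z(je,y+je)\|
\end{equation}
have the same law. Let $x=x^0+k^*e$, where $k^*$ maximizes $H$. By \eqref{eq:far},
there is a constant $K$ such that $|k^*|\le Kn^{2/3}$ with probability at least
$0.99$. On this event and $\Omega_n$, Proposition~\ref{prop:lpp} gives
\begin{equation}
X'-X\ge\big[G(x,y+je)-G(x,y)\big]+\big[G(je,x)-G(0,x)\big]-C\eta .
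\end{equation}
We apply Proposition~\ref{prop:local} with $\e=0.01$ to the upper half for the
first bracket, and to the reflected lower half for the second. Part (c) is uniform
in the starting point, so the randomness of $x$ does no harm. The linear terms
cancel again. For large $n$, with probability at least $0.95$,
\begin{equation}
X'-X\ge W_j-3\log^4n .
\end{equation}
Here $W_j$ is a sum of $2j$ independent steps as in
Proposition~\ref{prop:local}(b), and $M$ does not depend on $\theta$.

The mean of $W_j$ is at least $-CM\theta n^{1/3}$, and its standard deviation is
at least $c\sqrt\theta\,n^{1/3}$. We fix $\theta$ small. The central limit theorem
then gives $\P(W_j\ge2c_1n^{1/3})\ge1/4$ for some $c_1>0$ and all large $n$.
Therefore $\P(X'-X\ge c_1n^{1/3})\ge1/5$, and
\begin{equation}
4\Var X\ge\E(X'-X)^2\ge c_1^2n^{2/3}/5 .
\end{equation}
This completes the proof of \eqref{eq:var}. \qed

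\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}

For some $\delta>0$ and all large $n$, we have $y^{(n)}\in\CC_\delta$. Since $F$
is continuous and homogeneous, $F(y^{(n)})/n\to F(\xi)$. Convergence in $L^2$
follows from \eqref{eq:var}. Almost sure convergence follows from \eqref{eq:tail}
with $s=n^{1/3}$ and the Borel--Cantelli lemma. \qed

\end{document}
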